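\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\core}{\mathfrak{c}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Perf}{\mathrm{Perf}\,}
\newcommand{\Sh}{\mathrm{Sh}}
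\newcommand{\msh}{\mu\mathrm{sh}}
\newcommand{\mhom}{\mu\mathrm{hom}}
\newcommand{\ms}{\mathrm{SS}}
\newcommand{\Rep}{\mathrm{Rep}}

\title{The Fukaya category of a quiver variety is formal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Fukaya category of every Nakajima quiver variety whose graph has no loops. Over $\bC$, the proper modules over the wrapped category, which include all closed exact Lagrangian branes, are the perfect modules over a cyclotomic quiver Hecke algebra with zero differential. Consequently, any collection of compact complex Lagrangian branes in a quiver variety has formal Floer algebra, and the whole compact Fukaya category of the $(k,k)$-nilpotent slice is the derived category of Khovanov's arc algebra. The main step applies to hyperk\"ahler quotients by arbitrary connected reductive groups. It presents the Fukaya category as a localisation of a category of equivariant constructible sheaves, by averaging a doubled microsheaf over the group.
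\end{abstract}

\maketitle

\section{Introduction}

Nakajima's quiver varieties realise the integrable highest weight representations of a symmetric Kac--Moody algebra in their middle homology \cite{Na}. They are also exact symplectic manifolds, and one expects their Fukaya categories to categorify the same representations. The candidate answer is the cyclotomic quotient of the quiver Hecke algebra of Khovanov--Lauda and Rouquier \cite{KL,Ro}. That algebra is known to govern the parallel constructions using perverse sheaves \cite{Zh} and deformation quantisation \cite{W3}.

On the symplectic side, there are results for special families. For quiver varieties of complex dimension two, see \cite{ST,EL}. In higher dimensions, Abouzaid and Smith \cite{AS1,AS2} studied the nilpotent slices $\cY_k$, which are quiver varieties of type $A$. They proved that the Lagrangians attached to crossingless matchings have formal Floer algebra in characteristic zero, and identified it with Khovanov's arc algebra $H_k$. Mak and Smith \cite{MS} extended this to Fukaya--Seidel categories of slices with two Jordan blocks. Both arguments use an embedding in a Hilbert scheme of points, which a general quiver variety lacks. Hypertoric varieties are treated in \cite{CGH}, and an equivalence of abelian categories between perverse microsheaves and quantised modules is given in \cite{CKNS}. Quiver Hecke algebras also occur in the Floer theory of a different class of spaces, the multiplicative Coulomb branches \cite{ADLSZ}. Here we treat all quiver varieties without loops, and all their closed exact Lagrangians.

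We fix notation for the statements. Let $\Gamma$ be a finite graph without loops, with vertex set $I$ and with $a_{ij}$ edges between $i$ and $j$. For $v,w\in\bZ_{\geq 0}^I$, let $M=M(v,w)$ be the smooth quiver variety, equipped with the real part of its holomorphic symplectic form. It is a Weinstein manifold, and its core $\core$ is Nakajima's projective Lagrangian subvariety. Floer complexes are $\bZ$-graded, and their signs are twisted by the background class
\begin{equation}\label{eq:background}
b=\sum_i\Big(w_i+\sum_j a_{ij}v_j\Big)\,c_1(V_i)\ \in H^2(M;\bZ/2),
\end{equation}
where the $V_i$ are the tautological bundles. This class vanishes for $\cY_k$.

Write $\cW(M)$ for the wrapped Fukaya category and $\cP(M)$ for the category of proper $\cW(M)$-modules, meaning those with finite-dimensional values. The Fukaya category $\cF(M)$ of closed exact Lagrangian branes is a full subcategory of $\cP(M)$. The larger category also accommodates the singular components of the core. Finally, put $\beta=\sum v_i\alpha_i$, and let $R^w(\beta)$ be the cyclotomic quiver Hecke algebra, viewed as a dg algebra with its usual grading and zero differential.

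\begin{Theorem}\label{thm:main}
For all $\Gamma$, $v$ and $w$, there is a quasi-equivalence over $\bC$
\[
\cP(M(v,w))\ \simeq\ \Perf R^w(\beta).
\]
In particular, $\cF(M)$ embeds fully faithfully in $\Perf R^w(\beta)$. The category $\cP(M)$ has a set of generators, one for each irreducible component of the core, whose endomorphism $A_\infty$-algebra is formal.
\end{Theorem}

By \cite{KK,W1}, it follows that $\bigoplus_v\cP(M(v,w))$ carries a categorical action of the Kac--Moody algebra. We give two geometric consequences.

\begin{Corollary}\label{cor:complex}
Let $L_1,\dots,L_r$ be compact connected complex Lagrangian submanifolds of a quiver variety, equipped with rank one brane structures. Then $\bigoplus_{i,j}CF^*(L_i,L_j)$ is formal.
\end{Corollary}

Smith conjectured formality for cleanly intersecting compact complex Lagrangians in a hyperk\"ahler manifold \cite{SV}, and Mladenov \cite{Ml} has proved an analogue for deformation quantisation modules. Corollary \ref{cor:complex} is the Floer-theoretic statement for quiver varieties, with the sign convention \eqref{eq:background} and with no condition on the intersections. It is false in characteristic two, already for the $D_n$-Milnor fibres \cite{EL}.

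\begin{Corollary}\label{cor:slice}
The split-closed derived category of all closed exact Lagrangian branes in $\cY_k$ is equivalent to $\Perf H_k$.
\end{Corollary}

In \cite{AS1,AS2} the same description was obtained for the subcategory generated by the matching Lagrangians. We do not compare the two equivalences, nor do we consider braid group actions.

Theorem \ref{thm:main} rests on a general result about hyperk\"ahler quotients $M$ of $T^*X$, where $X$ is a representation of a reductive group $G$. Theorem \ref{thm:local} identifies $\cP(M)$ with the quotient of the category of constructible sheaves on $X/G$ with nilpotent microsupport by those with unstable microsupport. For tori, a result of this kind is \cite[Corollary 6.1.10]{CGH}, and there are analogues for $\cD$-modules in \cite{BPW,MN}. The difficulty is that a microsheaf on $M$ is given only locally, and only over the stable locus, so it need not visibly come from a sheaf. We first realise it by a non-equivariant sheaf, using the doubling construction of Guillermou and Nadler--Shende, and then average over $G$. Since $G$ acts properly on stable points, averaging does not alter the microsheaf. An estimate of Tamarkin shows that all the microsupport it creates is nilpotent.

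\medskip
\noindent\textbf{Outline of the paper.} Section \ref{sec:algebra} is algebraic, and exhibits the cyclotomic quotient as a derived localisation. Section \ref{sec:geometry} proves the general localisation theorem, and Section \ref{sec:count} bounds the number of simple objects in the same generality. Section \ref{sec:quiver} specialises to quivers and proves the results stated above.

\subsection*{Conventions}
Categories are dg or $A_\infty$-categories over $\bC$, and all functors are derived. For sheaf theory we follow \cite{KS}. We write $\ms$ for microsupport and $\ms^\infty$ for its image in the cosphere bundle. Quiver Hecke algebras are isomorphic to their opposites, so passing to opposite categories is harmless, and we do so without comment.

\section{Formality results}\label{sec:algebra}

\subsection{Quiver Hecke algebras}
Let $Q$ be a quiver without loops, with $h_{ij}$ arrows from $i$ to $j$. The algebra $R(\beta)$ of \cite{KL,Ro} is generated by idempotents $e(\bi)$, indexed by words $\bi=(i_1,\dots,i_m)$ of weight $\beta$, together with dots $x_k$ and crossings $\tau_k$. We define it using the polynomials $(u'-u)^{h_{ij}}(u-u')^{h_{ji}}$, and grade it by
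\[
\deg x_k=2,\qquad \deg\tau_ke(\bi)=-(\alpha_{i_k},\alpha_{i_{k+1}}).
\]
Up to isomorphism it is independent of the orientation, and it has an automorphism reversing all words. The cyclotomic quotient $R^w(\beta)$ is obtained by killing the elements $x_1^{w_{i_1}}e(\bi)$. We write $\circ$ for the induction product of modules, which is exact.

\begin{Theorem}[{Kang--Kashiwara \cite[Theorems 4.7 and 6.2]{KK}}]\label{thm:KK}
\leavevmode
\begin{enumerate}
\item For a graded $R^w(\beta)$-module $N$ there is, up to a grading shift of the first term, an exact sequence of graded $R(\beta+\alpha_i)$-modules
\[
0\to R(\alpha_i)\circ N\to N\circ R(\alpha_i)\to R^w(\beta+\alpha_i)e(\beta,i)\otimes_{R^w(\beta)}N\to 0 .
\]
\item Up to shift, the number of indecomposable graded projective $R^w(\beta)$-modules is $\dim V(w)_{w-\beta}$, where $V(w)$ is the integrable representation of highest weight $w$.
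\end{enumerate}
\end{Theorem}

\subsection{The cyclotomic quotient as a localisation}
Form a quiver $Q^\infty$ by adding to $Q$ a vertex $\infty$, and $w_i$ arrows from $i$ to $\infty$ for each $i$. Let $R^\infty$ denote its quiver Hecke algebra. A word of weight $\beta+\alpha_\infty$ contains the letter $\infty$ exactly once, and the dot on that strand defines a central element $z$. Put
\begin{equation}\label{eq:T}
T=R^\infty(\beta+\alpha_\infty)/(z),\qquad \epsilon=\sum_{i_1\neq\infty}e(\bi),\qquad \bar T=T/T\epsilon T .
\end{equation}
By definition, $\bar T$ is the cyclotomic quotient of $R^\infty(\beta+\alpha_\infty)$ for the fundamental weight of the vertex $\infty$. By \cite[Theorem 4.18]{W1}, it is also isomorphic to $R^w(\beta)$.

\begin{Proposition}\label{prop:algebra}
Regard $T$ as a dg algebra with zero differential. The right orthogonal of $T\epsilon$ in $\Perf T$ is equivalent to $\Perf\bar T$.
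\end{Proposition}

\begin{proof}
Call a graded $T$-module \emph{negligible} if it has a finite resolution by finite sums of shifts of modules $Te(\bj)$ with $j_1\neq\infty$. Negligible modules are closed under extension. We claim that the kernel $J_\bi$ of $Te(\bi)\to\bar Te(\bi)$ is negligible for every word $\bi$.

This is clear if $i_1\ne\infty$, or if $\bi=(\infty)$. Otherwise write $\bi=(\bj,i)$ with $j_1=\infty$, put $N=\bar Te(\bj)$, and argue by induction on the length. Theorem \ref{thm:KK}(1) for $Q^\infty$ shows that $J_\bi$ is an extension of a shift of $R^\infty(\alpha_i)\circ N$ by $J_\bj\circ R^\infty(\alpha_i)$. For any word $\bj'$ we have
\[
Te(\bj')\circ R^\infty(\alpha_i)=Te(\bj',i),\qquad R^\infty(\alpha_i)\circ Te(\bj')=Te(i,\bj').
\]
The first identity shows that $J_\bj\circ R^\infty(\alpha_i)$ is negligible. By the inductive hypothesis $N$ has a finite resolution by sums of shifts of modules $Te(\bj')$, so the second identity shows that $R^\infty(\alpha_i)\circ N$ is negligible. This proves the claim.

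Totalising these resolutions gives a triangle $J\to T\to\bar T$ of perfect dg modules, with $J$ in the thick subcategory generated by $T\epsilon$. Moreover $\Hom_T(T\epsilon,\bar T)=\epsilon\bar T=0$. The right orthogonal of $T\epsilon$ is therefore the thick subcategory generated by $\bar T$. Finally $\Hom_T(\bar T,\bar T)\simeq\Hom_T(T,\bar T)=\bar T$, so restriction $\Perf\bar T\to\Perf T$ is fully faithful.
\end{proof}

\section{Geometry generalities}\label{sec:geometry}

\subsection{Set-up}
Let $G$ be a connected complex reductive group, $X\neq 0$ a representation, and $\theta$ a character. Write $e=(x,\xi)$ for points of $E=T^*X$, and $\mu$ for the complex moment map. Let $\Lambda\subset\mu^{-1}(0)$ be the subset on which all invariant polynomials without constant term vanish.

\begin{Hypothesis}\label{hyp}
\leavevmode
\begin{enumerate}
\item The only $G$-invariant polynomials on $X$ are the constants.
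\item Every $\theta$-semistable point of $\mu^{-1}(0)$ has trivial stabiliser, and there is at least one such point.
\item The variety $\Lambda$ is Lagrangian.
\end{enumerate}
\end{Hypothesis}

Let $E^s\subset E$ be the open set of stable points with trivial stabiliser, on which $G$ acts freely and properly. The quotient
\[
M=(\mu^{-1}(0)\cap E^s)/G
\]
is a smooth variety of complex dimension $2n$, projective over its affinisation. The form $\mathrm{Re}\langle\xi,dx\rangle$ descends to a real analytic Liouville form $\lambda$ on $M$, whose flow rescales $\xi$. By (1), homogeneous non-constant invariants have positive degree in $\xi$. The core is therefore the projective Lagrangian variety $\core=(\Lambda\cap E^s)/G$.

Present $M$ as a hyperk\"ahler quotient, and let $J$ be the complex structure with K\"ahler form $d\lambda$. Then $\lambda=-d^c_J\varphi$, where $\varphi$ is a constant multiple of $|\xi|^2$, and $\varphi$ is proper by (1). So $(M,J)$ is Stein of finite type, and $M$ is Weinstein after a small perturbation.

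Let $\fX$ be the stack $X/G$. Let $\Sh_\Lambda(\fX)$ be the category of bounded constructible equivariant complexes with microsupport in $\Lambda$. We call an object \emph{unstable} if its microsupport is disjoint from $E^s$.

\subsection{The Fukaya category}
Let $U$ be a second copy of the $G$-space $E^s$, and consider the smooth variety
\[
Y=(X\times U)/G\ \stackrel{p}{\longrightarrow}\ \fX .
\]
Points of $T^*Y$ are $G$-orbits of triples $(e,u,\eta)$ with vanishing moment map, where $e\in E$ and $\eta\in T_u^*U$. Let $(t,\tau)$ be coordinates on $T^*\bR$. By setting $\tau=1$, we identify $J^1Y=T^*Y\times\bR$ with the part of $S^*(Y\times\bR)$ where $\tau>0$. We treat $J^1X$ in the same way.

The conditions $\eta=0$ and $e\in E^s$ define a coisotropic submanifold $C\subset T^*Y$. It fibres over $M$ with fibre $U$, and the canonical one-form restricts on it to the pull-back of $\lambda$. The fibration has a section
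\[
s\colon M\to C,\qquad [e]\mapsto[e,e,0].
\]
Let $V\to M$ be the vertical tangent bundle along $s$, of real rank $k$. Then $s$ embeds $M\times\bR$ as a contact submanifold of $J^1Y$, and $V$ is a Lagrangian subbundle of its normal bundle. The corresponding thickening of the core is the Legendrian $K=C|_\core\times\{0\}$.

This is the data used in \cite{NS} to define microsheaves on $\core$: they are the microsheaves supported on $K$, defined near $s(\core)\times\{0\}$. Morphisms are sections of $\mhom$ along that set. The associated stable polarisation of $M$ is $[TY]-[V]=[X]-[\mathfrak g]$, whose second Stiefel--Whitney class is $c_1(X)$ mod $2$. We use this polarisation for the gradings and signs in $\cW(M)$. Write $\msh(M)$ for the category of microsheaves on $\core$ whose microstalks have finite-dimensional total cohomology.

\begin{Theorem}[{Ganatra--Pardon--Shende \cite[Theorem 1.4]{GPS}}]\label{thm:GPS}
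Suppose a stably polarised real analytic Liouville manifold has subanalytic isotropic core, and is Weinstein up to deformation. Then $\Perf\cW^{op}$ is equivalent to the category of compact objects in microsheaves on the core. The equivalence takes a homological cocore at a smooth Lagrangian point of the core to a corepresentative of the microstalk there.
\end{Theorem}

These corepresentatives generate, so $\cP(M)\simeq\msh(M)$. For $F\in\Sh_\Lambda(\fX)$, put
\[
A_F=p^*F\boxtimes\bC_{(-\infty,0)} .
\]
Near $s(\core)\times\{0\}$ its microsupport lies in $K$, so microlocalisation defines a functor
\[
\rho\colon\Sh_\Lambda(\fX)\longrightarrow\msh(M).
\]
The kernel of $\rho$ consists of the unstable objects.

\begin{Theorem}\label{thm:local}
Under Hypothesis \ref{hyp}, the functor $\rho$ has a fully faithful right adjoint. Hence $\cP(M)$ is equivalent to the quotient of $\Sh_\Lambda(\fX)$ by the unstable objects, and also to the right orthogonal of these objects.
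\end{Theorem}

The proof occupies the rest of the section. Fix an object $S\in\msh(M)$.

\subsection{Doubling}
We work over a relatively compact neighbourhood of $\core$. Choose a real analytic metric and orthogonal connection on $V$. The metric amounts to an invariant family of norms $|\cdot|_e$ on $E$. After rescaling it, the formula $u=e+y$ embeds the disc bundle $\{|y|\leq 3\}\subset V$ in $C$.

The coisotropic neighbourhood theorem extends this to an analytic contact embedding into $J^1Y$ of a neighbourhood of that disc bundle in the model
\[
\big((V\oplus V^*)\times\bR,\ \ dt'+\lambda+\langle\eta',\nabla y\rangle\big).
\]
The embedding is the identity where $\eta'=0$. It satisfies
\begin{equation}\label{eq:estimates}
u-e=y+O(|\eta'|),\qquad t=t'+O(|\eta'|),\qquad \eta=\eta'+O(|\eta'|^2).
\end{equation}
For the last estimate, note that $\eta$ and $\eta'$ both linearise to the identification, given by the symplectic form, of the normal bundle of $C$ with the dual of its characteristic distribution.

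An $O(k)$-invariant Legendrian $\Sigma\subset J^1\bR^k$ with small $\eta'$-coordinate determines a Legendrian in the model, fibred over $\core$ with fibre $\Sigma$. We denote it by $\core\times\Sigma$. An $O(k)$-invariant contact Hamiltonian on $J^1\bR^k$ defines a function on the model. Along $\core\times\Sigma$, its flow moves the $M$-coordinate only in the direction of the Liouville field, which preserves $\core$. So invariant isotopies of $\Sigma$ induce ambient contact isotopies of $\core\times\Sigma$.

Choose functions $f_\pm$ on $[0,2]$ with $f_-<f_+$ on $[0,2)$, such that
\[
f_+=0\text{ on }[0,1],\qquad f_+'>0\text{ on }(1,2],\qquad f_-(0)=-1,\qquad f_-'>0\text{ on }(0,2].
\]
We require the graphs $t'=f_\pm(|y|)$ to meet in a cusp along $|y|=2$, forming the front of a smooth Legendrian sphere. For small $\delta>0$, let $\Sigma_\delta$ be the sphere with front $t'=\delta f_\pm(|y|)$, and put
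\[
\widehat K=\core\times\Sigma_\delta\subset J^1Y .
\]
On both sheets $\eta'=-\delta f'_\pm\,d|y|$ is a non-positive multiple of $d|y|$. Let $\widetilde K$ be the preimage of $\widehat K$ in $J^1(X\times U)$.

\begin{Lemma}\label{lem:shape}
For small $\delta$ the following hold.
\begin{enumerate}
\item The part of $\widehat K$ where $\eta=0$ consists of the disc bundle $\{|y|\le1\}$ over $\core$ at height $t=0$, and of $s(\core)$ at height $t=-\delta$.
\item Let $e\in\Lambda\cap E^s$, and put $r(u)=|u-e|_e$. There are a neighbourhood $\Omega$ of $(e,0)$ in $J^1X$ and a ball $U_e\subset U$ around $e$ with the following property. At each point of $\widetilde K$ lying over $\Omega$, we have $r(u)<5/2$, and $\eta$ either vanishes or makes an angle at least $3\pi/4$ with $dr$. If $u\in U_e$, then $\eta=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{eq:estimates}, $\eta$ vanishes exactly where $\eta'$ does, which gives (1).

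For (2), by equivariance we may take $e$ in a fixed compact set. Since $G$ acts properly on $E^s$, the points in question then lie in a fixed compact set, and the estimates \eqref{eq:estimates} are uniform. On the lower sheet $t=\delta(f_-+O(f_-'))$. So there is $\vartheta\in(0,1)$, independent of $\delta$, such that $t<-\delta/2$ on the part of the lower sheet where $|y|\leq\vartheta$.

Choose $\Omega$ so small that it excludes these heights. Then $\eta=0$ whenever $|y|\leq\vartheta$. Over $\Omega$ we have $u-e=y+O(\delta)$. For $\delta\ll\vartheta$, it follows that on $|y|\geq\vartheta$ the direction of a non-zero $\eta$ is as close as we wish to that of $-dr$. Take $U_e=\{r<\vartheta/2\}$.
\end{proof}

We use the following form of the doubling theorem \cite[\S7]{NS}, \cite[\S4]{KuL}. Let $K_0$ be a compact subanalytic Legendrian with collared boundary in a cosphere bundle. Join two sufficiently close Reeb translates of $K_0$ by a standard cusp along the collar. Then every microsheaf on $K_0$ is the microlocalisation, along either prescribed sheet, of a sheaf microsupported at infinity on this double.

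\begin{Lemma}\label{lem:double}
There is a bounded, compactly supported sheaf $D$ on $Y\times\bR$ with $\ms^\infty(D)\subset\widehat K$, whose microlocalisation along $s(\core)\times\{0\}$ is $S$.

Let $T_c$ denote translation by $c$ in $t$. For every $c>0$, the continuation map $T_{-c}D\to T_cD$ factors through a compactly supported $\bR$-constructible sheaf $D'$.
\end{Lemma}

\begin{proof}
Microsheaves on $K$ are locally constant along the fibres of $C\to M$. So $S$ extends to the disc bundle $K_0=\{|y|\leq2\}\subset K$. The double of $K_0$ is $\core\times\Sigma$, for a sphere $\Sigma$ whose front consists of two disjoint rotationally symmetric graphs joined along a cusp. Any two such fronts are isotopic through such fronts. The doubling theorem, together with sheaf quantisation of contact isotopies \cite{GKS}, gives a sheaf $D$ with the required microsupport and microlocalisation.

Since $\ms(D)\subset\{\tau\geq0\}$, the direct image of $D$ to $Y$ is the local system $D|_{t\gg0}$. Replace $D$ by the cone on the map from the pull-back of that local system. This does not change $D$ microlocally, and now $D$ vanishes for $t\gg0$. Outside a large compact set with connected complement, $D$ is locally constant, and hence zero.

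Approximate $\Sigma_\delta$ by a real analytic invariant sphere. This moves $\widehat K$ to a subanalytic Legendrian, by a contact isotopy whose Hamiltonian is bounded by $c$. Let $D'$ be the image of $D$. It is weakly constructible \cite[Theorem 8.4.2]{KS} and has compact support. Its microstalks are those of $S$, up to shift, because microstalks are locally constant along the connected fibre $\Sigma_\delta$. So $D'$ is constructible, and $D$ is bounded. The continuation maps for non-negative isotopies \cite[\S4]{GKS} give the factorisation $T_{-c}D\to D'\to T_cD$.
\end{proof}

\subsection{Averaging}
We also write $p$ for the map $Y\times\bR\to\fX\times\bR$. Put $B=X\times\bR$, let $q\colon B\times U\to B$ be the projection, and let $\widetilde D$ be the pull-back of $D$ to $B\times U$. Then $p_*D$ is the equivariant sheaf $q_*\widetilde D$.

Although $q$ is not proper on the support of $\widetilde D$, there is an estimate due to Tamarkin \cite[\S1]{GS}. For a bounded sheaf $H$ on $B\times\bR^m$, every covector in the microsupport of its direct image to $B$ is a limit of covectors $\zeta_j\in T^*B$ such that
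\begin{equation}\label{eq:tamarkin}
(\zeta_j,u_j,\eta_j)\in\ms(H),\qquad |\eta_j|\to0 .
\end{equation}
Choose a complete $G$-invariant metric on $U$. A complete Riemannian manifold has a closed isometric embedding in some $\bR^m$ \cite{Mu}. So \eqref{eq:tamarkin} holds for $q_*\widetilde D$, with $|\eta_j|$ measured in the invariant metric.

\begin{Lemma}\label{lem:average}
We have $p_*D\cong F\boxtimes\bC_{[-\delta,0)}$ for some $F\in\Sh_\Lambda(\fX)$.
\end{Lemma}

\begin{proof}
By \eqref{eq:tamarkin}, the microsupport of $p_*D$ lies in $\{\tau\geq0\}$. Suppose it contains a point $(e,t)$ with $\tau=1$. Then there are points $(e_j,t_j,u_j,\eta_j)\in\widetilde K$ with $(e_j,t_j)\to(e,t)$ and $|\eta_j|\to0$.

The function $|\eta|$ is invariant, so a subsequence of their images in the compact set $\widehat K$ converges to a point with $\eta=0$. By Lemma \ref{lem:shape}(1), that point lies over $\core$, and $t\in\{-\delta,0\}$. An invariant polynomial on $E$ defines a continuous function on $T^*Y$. If it has no constant term, its values at the $e_j$ therefore tend to zero, and it vanishes at $e$. Also $\mu(e)=0$, by equivariance. So $e\in\Lambda$.

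On each component of $\bR\setminus\{-\delta,0\}$, the microsupport thus lies in $\{\tau=0\}$, and $p_*D$ is pulled back from $\fX$ \cite[Proposition 5.4.5]{KS}. It vanishes on the two unbounded components. The condition $\tau\geq0$ says that the restrictions to $t=-\delta$ and $t=0$ agree with the limits from the right. Hence $p_*D\cong F\boxtimes\bC_{[-\delta,0)}$ for a bounded sheaf $F$, and $\ms(F)\subset\Lambda$. In particular $F$ is weakly constructible.

It remains to see that the stalks of $F$ are finite-dimensional. Each is $\Gamma(W,F)$ for a small ball $W\subset X$. Take $c<\delta/2$ in Lemma \ref{lem:double}. Over the interval $I=(-\delta+c,-c)$, the map $T_{-c}\,p_*D\to T_c\,p_*D$ is an isomorphism. So $\Gamma(W,F)$ is a retract of the cohomology of $W\times I\times U$ with coefficients in the pull-back of $D'$.

Now $D'$ is constructible for a finite partition into globally subanalytic sets, since its support is compact. The set $W\times I\times U$ and its map to $Y\times\bR$ are semialgebraic. The pull-back is therefore also constructible for a finite globally subanalytic partition. Such a partition has a finite triangulation, so the cohomology is finite-dimensional.
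\end{proof}

Composing the restriction $\bC_{(-\infty,0)}\to\bC_{[-\delta,0)}$ with the counit gives a map $A_F\to p^*p_*D\to D$. Its microlocalisation is a morphism
\[
\kappa\colon\rho(F)\longrightarrow S .
\]

\begin{Lemma}\label{lem:counit}
The morphism $\kappa$ is an isomorphism.
\end{Lemma}

\begin{proof}
The first of the two maps is an isomorphism near $t=0$. Let $Z$ be the cone on $q^*q_*\widetilde D\to\widetilde D$. Fix $e$, $\Omega$ and $U_e$ as in Lemma \ref{lem:shape}(2), and a neighbourhood $\Omega_0$ of $(e,0)$ with compact closure in $\Omega$. It suffices to show that $\ms^\infty(Z)$ has no point lying over $\Omega_0\times U_e$.

By \cite[\S3]{GV}, there is a family of compactly supported sheaves $N$ on $B$, with $\ms^\infty(N)\subset\Omega_0$, which detects microsupport in $\Omega_0$. That is, $\ms^\infty(H)\cap\Omega_0=\emptyset$ if and only if $\Hom(N,H)=0$ for all these $N$. For each of them, define a sheaf on $U$ by
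\[
D_N(U')=\Hom(N\boxtimes\bC_{U'},\widetilde D).
\]
By \cite[Corollary 6.4.5 and Proposition 5.4.4]{KS}, the non-zero part of $\ms(D_N)$ lies in the closed cone spanned by those $(u,\eta)$ which occur in $\widetilde K$ over $\Omega$. Lemma \ref{lem:shape}(2) has three consequences.
\begin{itemize}
\item Outside $\{r\leq5/2\}$, the sheaf $D_N$ is locally constant. It vanishes there, since the restriction of $\widetilde D$ to $B\times\{u\}$ has no microsupport in $\Omega$.
\item On $U_e$, the sheaf $D_N$ is constant.
\item Where $r>0$, the covector $dr$ does not belong to $\ms(D_N)$.
\end{itemize}
By the microlocal Morse lemma \cite[Corollary 5.4.19]{KS}, the restriction $D_N(U)\to D_N(U')$ is an isomorphism for every ball $U'\subset U_e$. On the other hand,
\[
D_N(U)=\Hom(N,q_*\widetilde D)=\Hom(N\boxtimes\bC_{U'},q^*q_*\widetilde D).
\]
Hence $\Hom(N\boxtimes\bC_{U'},Z)=0$ for all balls, and so for all open sets, $U'\subset U_e$.

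Let $Z(U')$ be the direct image to $B$ of $Z|_{B\times U'}$. We have shown that it has no microsupport in $\Omega_0$. Viewed as a sheaf on $U_e$ with values in sheaves on $B$, the restriction of $Z$ is a colimit of objects $Z(U')\boxtimes\bC_{U''}$. None of these has microsupport over $\Omega_0$. This property is preserved by colimits \cite[\S3]{GV}, which completes the proof.
\end{proof}

\subsection{The adjunction}

\begin{Lemma}\label{lem:adjunction}
For every $F'\in\Sh_\Lambda(\fX)$, the map
\[
\Hom(F',F)\to\Hom(\rho F',S),\qquad f\mapsto\kappa\circ\rho(f),
\]
is a quasi-isomorphism.
\end{Lemma}

\begin{proof}
Put $A=A_{F'}$. Lemma \ref{lem:average} gives $\Hom(F',F)=\Hom(A,D)$, and the map in question becomes the composite
\begin{equation}\label{eq:twomaps}
\Hom(A,D)\to\Gamma\big(J^1Y,\mhom(A,D)\big)\to\Gamma\big(s(\core)\times\{0\},\mhom(A,D)\big).
\end{equation}

For the first arrow we follow the proof of the Sato--Sabloff sequence \cite[\S4]{KuL}. Let $\mathbf D$ be the sheaf on $Y\times\bR\times\bR_c$ with slices $T_cD$. Let $\mathcal G$ be the direct image to $\bR_c$ of $\mathcal{H}om(A\boxtimes\bC_\bR,\mathbf D)$. By Sato's triangle \cite[\S4.4]{KS}, the fibre of the first arrow is the stalk $\mathcal G_0$. (Here we use that $D$ has compact support, and that $\ms(D)$ has no non-zero covector with $\tau=0$. The latter makes restriction to the diagonal of $Y$ non-characteristic.)

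On $\ms(\mathbf D)$, the $dc$-component is $-\tau\leq0$. So $\ms(\mathcal G)$ contains only non-positive covectors, and $\mathcal G_0$ agrees with the limit from the left. Non-zero covectors occur only where $T_c\widehat K$ meets $\ms^\infty(A)$. Since $\eta=0$ on $\ms(A)$, Lemma \ref{lem:shape}(1) shows that this requires $c\in\{0,\delta\}$. Therefore $\mathcal G_0=\Hom(A,T_cD)$ for $c\ll0$. For such $c$, the sheaf $A$ agrees with $p^*F'\boxtimes\bC_\bR$ near the support of $T_cD$. As the direct image of $D$ to $Y$ vanishes, $\mathcal G_0=0$.

For the second arrow, $\mhom(A,D)$ is supported on the compact disc bundle $\{|y|\leq1\}\subset K$, and we view it as a sheaf on $C\times\{0\}$. By \cite[Corollary 6.4.3]{KS}, its microsupport lies in the normal cone $C(\ms(D),\ms(A))$, under the Hamiltonian identification of covectors with vectors. Under this identification, the restriction of a covector to a fibre of $C\to M$ is the $\eta$-component of the corresponding vector.

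We have $\eta=0$ on $\ms(A)$, while $\eta'$ is a non-positive multiple of $d|y|$ on $\widehat K$. By \eqref{eq:estimates}, the $\eta$-component of any vector in the normal cone is thus a non-positive multiple of $d|y|$. (As a check on the sign, $\mhom(\bC_{t<0},\bC_{t<f_+})$ is the constant sheaf on the closed unit disc.) So $d|y|$ does not lie in the microsupport of $\mhom(A,D)$ where $|y|>0$. By the microlocal Morse lemma, the second arrow in \eqref{eq:twomaps} is a quasi-isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Lemma \ref{lem:adjunction} shows that $\rho$ has a right adjoint, which takes $S$ to $F$, with counit $\kappa$. By Lemma \ref{lem:counit} the counit is invertible, so the adjoint is fully faithful.
\end{proof}

\section{Counting simple objects}\label{sec:count}

We continue to assume Hypothesis \ref{hyp}. The next bound is a weak form of the linear independence of characteristic cycles, a result of Baranovsky and Ginzburg quoted in \cite{BL}. We give a direct proof of what we need.

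\begin{Proposition}\label{prop:count}
The number of simple perverse sheaves in $\Sh_\Lambda(\fX)$ which are not unstable is at most $\dim H^{2n}(M)$, which is the number of irreducible components of $\core$.
\end{Proposition}

\begin{proof}
Let $\cD$ be the algebra of differential operators on $X$. By the Riemann--Hilbert correspondence, $m$ such sheaves give pairwise non-isomorphic simple equivariant $\cD$-modules $N_1,\dots,N_m$. Choose invariant good filtrations. Then $\mathrm{gr}\,N_i$ descends to a non-zero coherent sheaf $\mathcal E_i$ on $M$, supported on $\core$.

Take $\chi=\theta^\ell$ with $\ell\gg0$. By Serre's theorems, $\mathcal E_i(\ell)$ has no higher cohomology, and its space of sections is the space of semi-invariants $\mathrm{gr}\,N_i^\chi$. This space is non-zero and finite-dimensional. By the density theorem, some $a_j\in\cD$ acts as the identity on $N_j^\chi$ and as zero on the other $N_i^\chi$. Averaging over $G$, we may assume that $a_j\in\cD^G$.

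Quantum Hamiltonian reduction at $\chi$ gives a Zariski sheaf $\cA$ of flat, complete $\bC[[\hbar]]$-algebras quantising $\cO_M$, and a map from the Rees algebra of $\cD^G$ to $\Gamma(M,\cA)$. Each $\cO(k)$ lifts to a locally free $\cA$-module $P_k$, with $P_0=\cA$; see \cite[\S\S3 and 5]{BPW}. Microlocalise the completed Rees module of $N_i$ and take $\chi$-semi-invariants. This gives a flat, complete $\cA$-module $\cN_i$ with $\cN_i/\hbar=\mathcal E_i(\ell)$. Its derived sections form the completed Rees module of $N_i^\chi$, as one checks modulo $\hbar$.

Let $\mathcal C$ be the dg category of the modules $P_k$, and $\widehat{HH}(\mathcal C)$ its $\hbar$-adically completed Hochschild chain complex over $\bC[[\hbar]]$. The functor $\Hom(-,\cN_i)$ takes values in perfect complexes, since $\core$ is compact. It therefore induces a linear map
\[
\mathrm{tr}_i\colon H^0\widehat{HH}(\mathcal C)\to\bC[[\hbar]].
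\]
This map takes the class of an endomorphism of $P_0$ to its trace on $\Gamma(M,\cN_i)$. For large $d$ we get $\mathrm{tr}_i(\hbar^da_j)=\delta_{ij}\hbar^d\dim N_i^\chi$. Hence
\begin{equation}\label{eq:lower}
m\leq\dim_{\bC((\hbar))}H^0\widehat{HH}(\mathcal C)[\hbar^{-1}].
\end{equation}

For an affine open set $W\subset M$, let $\mathcal K(W)$ be the completed Hochschild chain complex of $\cA(W)$. Fix a finite affine cover. Restriction and Morita invariance give a map from $\widehat{HH}(\mathcal C)$ to the \v Cech complex $\check C(\mathcal K)$. The bundles $\cO(k)$ generate $\Perf M$, so modulo $\hbar$ this is a quasi-isomorphism, by Keller's descent theorem \cite{Ke}. By completeness, it is a quasi-isomorphism.

The cohomology of $\mathcal K(W)/\hbar$ in degree $-j$ is $\Omega^j(W)$. By \cite{Br}, the Bockstein is the Poisson differential, and the symplectic star operator identifies the resulting complex with the shifted de Rham complex $\Omega^\bullet(W)[2n]$.

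Apply the d\'ecalage functor of \cite[\S6]{BMS}, setting $\mathcal K'=\eta_\hbar\mathcal K$. The complex $\mathcal K'(W)$ is derived complete, agrees with $\mathcal K(W)$ after inverting $\hbar$, and reduces modulo $\hbar$ to the Bockstein complex, naturally in $W$. So $\check C(\mathcal K')$ is a complete complex whose reduction computes $H^{2n+*}(M)$. It is therefore perfect, and its $H^0$ has rank at most $\dim H^{2n}(M)$. Together with \eqref{eq:lower}, this gives the bound. Finally, $M$ retracts to $\core$, which is projective of pure dimension $n$.
\end{proof}

\section{Formality via Lusztig's sheaves}\label{sec:quiver}

\subsection{Dictionary}
Orient $\Gamma$ without oriented cycles, obtaining a quiver $Q$. Then $Q^\infty$ is also acyclic. Fix vector spaces $V_i$ of dimension $v_i$, and put $V_\infty=\bC$. The data of Section \ref{sec:geometry} are as follows.
\begin{itemize}
\item The group is $G=\prod_{i\in I}GL(V_i)$. The representation $X$ is the space of representations of $Q^\infty$ on these vector spaces.
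\item The space $E$ parametrises representations of the doubled quiver. We choose $\theta$ so that a point is semistable precisely when it has no non-zero subrepresentation contained in $\bigoplus_{i\in I}V_i$. Such points have trivial stabiliser, and the quotient is $M(v,w)$ \cite[\S3]{Na}.
\item Invariant polynomials are generated by traces of oriented cycles. This gives Hypothesis \ref{hyp}(1). It also identifies $\Lambda$ with Lusztig's nilpotent variety for $Q^\infty$, which is Lagrangian \cite[\S12]{Lu}.
\item The class $c_1(X)$ mod $2$ is \eqref{eq:background}.
\end{itemize}
The core has $\dim V(w)_{w-\beta}$ irreducible components \cite[Theorem 10.2]{Na}. If $M$ is empty, then $R^w(\beta)=0$ by Theorem \ref{thm:KK}(2). If $v=0$, then $M$ is a point and $R^w(\beta)=\bC$. We exclude these trivial cases, so that Hypothesis \ref{hyp} holds.

\subsection{Generation}
Consider for the moment any acyclic quiver $Q'$ and dimension vector $v'$, with nilpotent variety $\Lambda'$. For a word $\bi$, take the smooth variety of pairs consisting of a representation and an increasing invariant flag with successive quotients of types $i_1,i_2,\dots$. Let $\cL_\bi$ be the direct image of its constant perverse sheaf to the space of representations. This is a sum of shifts of simple perverse sheaves, which we call \emph{Lusztig sheaves}. We use two facts about them.
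\begin{itemize}
\item The microsupport of $\cL_\bi$ lies in $\Lambda'$, and consists of representations of the doubled quiver which preserve a flag of type $\bi$ \cite[\S13]{Lu}.
\item There is a bijection between Lusztig sheaves and irreducible components of $\Lambda'$, under which the microsupport of each sheaf contains the corresponding component \cite[Theorem 6.2.2]{KSa}.
\end{itemize}

The next statement was conjectured by Lusztig. Hennecart \cite{He} proved it for affine quivers, and the general case is the subject of the preprint \cite{Pre}. We do not claim it as new, but it follows quickly from Section \ref{sec:count}.

\begin{Lemma}\label{lem:lusztig}
Every simple equivariant perverse sheaf on $\Rep(Q',v')$ with microsupport in $\Lambda'$ is a Lusztig sheaf.
\end{Lemma}

\begin{proof}
Frame $Q'$ by spaces $W'_i$ of dimension $w_i'\geq v_i'$. Pull the sheaves back to $\Rep(Q',v')\times\Hom(V',W')$, where they remain simple and distinct after a shift. A point with injective framing map is stable, so none of them is unstable. By Proposition \ref{prop:count}, their number is at most the number of components of the core of $M(v',w')$.

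A stable nilpotent representation has socle $V_\infty$, so the maps out of $V_\infty$ vanish. The core is thus the free quotient of an open subset of $\Lambda'\times\Hom(V',W')$, and has at most as many components as $\Lambda'$. The Lusztig sheaves already attain this number.
\end{proof}

Apply this to $Q'=Q^\infty$, and put $\cL=\bigoplus_\bi\cL_\bi$. The full gauge group of $Q^\infty$ is the product of $G$ with the scalars, which act trivially. So its simple equivariant perverse sheaves are the same as those of $G$. The microsupport of a constructible complex is the union of those of its perverse composition factors. Lemma \ref{lem:lusztig} therefore shows that $\cL$ split-generates $\Sh_\Lambda(\fX)$.

For the full gauge group, $\Ext^*(\cL,\cL)$ is $R^\infty(\beta+\alpha_\infty)$, by the theorem of Varagnolo and Vasserot \cite{VV}. Restricting to $G$ kills the Chern class $z$ of $V_\infty$, and gives the algebra $T$ of \eqref{eq:T}.

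The dg algebra $\Hom_\fX(\cL,\cL)$ is formal \cite[\S4]{W2}, \cite[Appendix B]{PV}. Indeed, its cohomology is the equivariant Borel--Moore homology of varieties stratified by affine bundles over flag varieties. It is therefore pure, and purity implies formality in characteristic zero. We obtain an equivalence
\begin{equation}\label{eq:perfT}
\Sh_\Lambda(\fX)\simeq\Perf T,\qquad \cL_\bi\mapsto Te(\bi).
\end{equation}
Up to shift, it matches Lusztig sheaves with indecomposable graded projective modules.

\begin{Lemma}\label{lem:kernel}
Under \eqref{eq:perfT}, the unstable objects form the thick subcategory generated by $T\epsilon$.
\end{Lemma}

\begin{proof}
If $i_1\neq\infty$, then every point of $\ms(\cL_\bi)$ has a non-zero subrepresentation inside $V_{i_1}$. So $T\epsilon$ is unstable.

The Lusztig sheaves which are not shifted summands of $T\epsilon$ correspond to the indecomposable projective $\bar T$-modules. By Theorem \ref{thm:KK}(2), there are $\dim V(w)_{w-\beta}$ of them. This is also the number of components of $\Lambda$ which meet $E^s$, and the Lusztig sheaves attached to those components are not unstable. Hence the unstable Lusztig sheaves are exactly the shifted summands of $T\epsilon$. An unstable complex is an iterated extension of shifts of these.
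\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:local}, the category $\cP(M)$ is the right orthogonal of the unstable objects in $\Sh_\Lambda(\fX)$. By \eqref{eq:perfT} and Lemma \ref{lem:kernel}, this is the right orthogonal of $T\epsilon$ in $\Perf T$. Proposition \ref{prop:algebra} identifies it with $\Perf\bar T=\Perf R^w(\beta)$.

Under these equivalences, $\rho(\cL_\bi)$ corresponds to $\bar Te(\bi)$. The Lusztig sheaves attached to the components of $\core$ thus become the indecomposable graded projective modules. These generate, and their endomorphism algebra is formal, because $\bar T$ has zero differential.
\end{proof}

\subsection{Complex Lagrangians}

\begin{proof}[Proof of Corollary \ref{cor:complex}]
A compact connected complex Lagrangian $L$ lies in a fibre of the affinisation map. That map is semismall \cite[\S10]{Na}, and the origin is its only stratum of dimension zero. So $L$ is an irreducible component of $\core$.

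We compute the microstalk of the corresponding microsheaf at a smooth point $m\in\core$. By Theorem \ref{thm:GPS}, it is the morphism complex from $L$ to a homological cocore at $m$. The K\"unneth functor $L\mapsto L\times i\bR$ into the wrapped category of $M\times\bC$, stopped at $\core\times\{\pm\infty\}$, is fully faithful \cite{GPS0}. By definition, it takes a homological cocore to the linking disc $\Delta_m$ at $(m,\infty)$.

Rotating $i\bR$ positively towards $\bR$ gives a cofinal wrapping of $L\times i\bR$, since its ends converge to the stop. The disc $\Delta_m$ meets $\core\times\bR$ in a single transverse point, which lies over $m$. So the wrapped Lagrangian eventually meets $\Delta_m$ once transversally if $m\in L$, and is disjoint from it otherwise. The microstalk has total dimension one along $L$, and vanishes along the other components.

By Theorem \ref{thm:local}, the microsheaf is $\rho(F)$ for a constructible complex $F$. Microstalks at generic points of $\Lambda$ are exact for the perverse $t$-structure, up to shift. Hence exactly one perverse composition factor $N$ of $F$ is not unstable, and $\rho(F)$ is a shift of $\rho(N)$. By Lemma \ref{lem:lusztig}, $N$ is a Lusztig sheaf.

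Each $L_i$ therefore corresponds to a shift of an indecomposable graded projective $R^w(\beta)$-module. The endomorphism algebra of a sum of such modules is formal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:slice}]
Take the graph $A_{2k-1}$, with $v_i=\min(i,2k-i)$, with $w_k=2$, and with all other $w_i=0$. Then $w-\beta=0$, so $b=0$. The core of $M$ is the $(k,k)$ Springer fibre, and the Stein manifold $(M,J)$ is a regular fibre $\cY_k$ of the adjoint quotient on the slice \cite{Ma,Man}. Two finite type Stein structures on one complex manifold have exact symplectomorphic completions \cite{CE}. So $\cF(\cY_k)\simeq\cF(M)$.

The components of the core are smooth \cite{Fu} and homeomorphic to $(S^2)^k$ \cite{RT}. They are thus simply connected and spin, and admit brane structures. By the preceding proof they correspond to indecomposable projective modules. These are distinct even up to shift, because the microsheaves have different supports. By counting, all indecomposable projectives arise in this way.

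Hence $\cF(M)$ split-generates $\cP(M)\simeq\Perf R^w(\beta)$. In this case $R^w(\beta)$ is graded Morita equivalent to $H_k$, by a theorem of Brundan and Stroppel \cite{BS}.
\end{proof}

\end{document}
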